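\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\hP}{\widehat\Phi}
\newcommand{\bangle}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\setlist[enumerate]{leftmargin=2em}

\title[Clearing-out for $SU(2)$ Yang--Mills--Higgs on $4$-manifolds]{Clearing-out for the $SU(2)$ Yang--Mills--Higgs functional with Higgs self-interaction on $4$-manifolds}
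\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every coupling constant $\lambda>0$, we prove a small-energy regularity theorem at the codimension-three scaling for arbitrary critical points of the $\ep$-scaled $SU(2)$ Yang--Mills--Higgs energy $\cY_\ep$ on $4$-manifolds. On a ball of radius $r$, its energy threshold exceeds the classical one by a factor of order $r/\ep$. The proof uses no monotonicity formula and no stability assumption. We deduce an energy gap on $4$-manifolds of bounded geometry, and a Liouville theorem on $\RR^4$ under the optimal, linear, growth condition. Next, given critical points with $\ep^{-1}\cY_\ep$ bounded, we show that as $\ep\to0$ they become abelian, with smooth convergence of the energy density, away from a closed set of finite length. Up to finitely many points, this set is a stationary network of geodesics. Finally, in every dimension $n\ge5$, we construct solutions for which both the regularity theorem and codimension-three monotonicity fail.
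\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an $SU(2)$-bundle over a complete, connected, oriented Riemannian manifold $(M^n,g)$, and fix a coupling constant $\lambda>0$. For $\ep>0$, a connection $\nabla$ on $E$ with curvature $F$ and a section $\Phi$ of the adjoint bundle have \textbf{Yang--Mills--Higgs energy}
\[
\cY_\ep(\nabla,\Phi)=\int_M e_\ep\vol_g,\qquad e_\ep=\ep^2|F|^2+|\nabla\Phi|^2+\frac{\lambda w^2}{\ep^2},\qquad w=\frac{1-|\Phi|^2}{2}.
\]
By a \emph{solution} we always mean a smooth solution of the Euler--Lagrange system
\begin{equation}\label{eq:YMH}
\ep^2d_\nabla^*F=[\nabla\Phi,\Phi],\qquad \nabla^*\nabla\Phi=\lambda\ep^{-2}w\Phi .
\end{equation}
A solution is \emph{reducible} if $|\Phi|\equiv1$ and $\nabla\Phi\equiv0$, in which case $F$ is $\Phi$ times a harmonic $2$-form. It is \emph{trivial} if in addition $F\equiv0$. We attach to a solution its \textbf{energy measure} and its \textbf{Higgs measure},
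\[
\mu_\ep=\ep^{-1}e_\ep\vol_g,\qquad \nu_\ep=\ep^{-1}\big(2|\nabla\Phi|^2+4\lambda\ep^{-2}w^2\big)\vol_g\le4\mu_\ep .
\]

A monopole of width $\ep$ spread along a submanifold of codimension three has $\mu_\ep(B_r)\sim r^{n-3}$. One therefore hopes for a \emph{clearing-out} property: if $r^{3-n}\mu_\ep(B_r)$ is small, then the solution is almost reducible on $B_{r/2}$. The classical regularity theorem of gauge theory, however, requires $\mu_\ep(B_r)\ll\ep r^{n-4}$. Between the two thresholds there is room for about $r/\ep$ instantons, and no monotonicity formula is available to rule them out. This paper decides in which dimensions $n\ge4$ clearing-out holds.

\subsection{Statements}
We measure the geometry of $M$ by a number $\kappa\ge0$ such that
\begin{equation}\label{eq:bg}
\inj(M)\ge\kappa^{-1},\qquad |\nabla^iR_g|\le\kappa^{i+2}\quad\text{for }0\le i\le20 .
\end{equation}
Every closed manifold satisfies \eqref{eq:bg} for some $\kappa$, and $\kappa=0$ corresponds to Euclidean space.

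\begin{thm}[Clearing-out]\label{thm:main}
There exist $c,C>0$ depending only on $\lambda$, and for each $\Lambda\ge1$ a constant $\eta=\eta(\lambda,\Lambda)>0$, with the following property. Let $(M^4,g)$ satisfy \eqref{eq:bg}, and let $(\nabla,\Phi)$ be a solution on a ball $B_r\subset M$ with $|\Phi|\le1$. Suppose that $\ep\le\eta r$, that $\kappa\,(r+\mu_\ep(B_r))\le c$, and that
\[
\mu_\ep(B_r)\le\Lambda r,\qquad \nu_\ep(B_r)\le\eta r .
\]
Then on $B_{r/2}$ we have
\begin{align}
\ep^{-1}e_\ep&\le Cr^{-4}\mu_\ep(B_r),\label{eq:main1}\\
\ep^{-1}\big(|\nabla\Phi|^2+\ep^{-2}w^2+\ep^2|[F,\Phi]|^2\big)&\le Ce^{-cr/\ep}\,r^{-4}\nu_\ep(B_r).\label{eq:main2}
\end{align}
\end{thm}

In particular, the theorem applies when $r^{-1}\mu_\ep(B_r)$ is small, and \eqref{eq:main1} then passes this smallness to all smaller scales. The bound $|\Phi|\le1$ is automatic for solutions defined on all of $M$. A first consequence is the following.

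\begin{thm}[Gap theorems]\label{thm:gap}\
\begin{enumerate}
\item[(a)] Let $(M^4,g)$ satisfy \eqref{eq:bg}. There exists $\theta_{\rm gap}=\theta_{\rm gap}(\lambda,\kappa)>0$ such that, for $\ep\le\theta_{\rm gap}$, every solution on $M$ with $\ep^{-1}\cY_\ep\le\theta_{\rm gap}$ is reducible.
\item[(b)] There exists $\theta_\lambda>0$ such that, for any $\ep>0$, every non-trivial solution on $\RR^4$ satisfies $\liminf_{R\to\infty}R^{-1}\mu_\ep(B_R)\ge\theta_\lambda$.
\end{enumerate}
\end{thm}

The linear rate in (b) is attained by the product of the 't~Hooft--Polyakov monopole with a line. Next, we describe the limit $\ep\to0$.

\begin{thm}[Asymptotic limit as $\ep\to0$]\label{thm:limit}
Let $(M^4,g)$ satisfy \eqref{eq:bg}, and let $(\nabla_i,\Phi_i)$ be solutions on $M$ with $\ep_i\to0$ and $\ep_i^{-1}\cY_{\ep_i}(\nabla_i,\Phi_i)\le\Lambda$. After passing to a subsequence, there are a closed set $S$ with $\cH^1(S)\le C_\lambda\Lambda$, an $L^2$ harmonic $2$-form $h$ on $M$, and a stationary rectifiable $1$-varifold $V$ such that the following hold.
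\begin{enumerate}
\item[(a)] On compact subsets of $M\setminus S$, both $|\nabla_i\Phi_i|$ and $1-|\Phi_i|$ decay exponentially in $1/\ep_i$, and
\[
\ep_i^{1/2}\bangle{F_{\nabla_i},\Phi_i}\to h,\qquad \ep_i^{-1}e_{\ep_i}\to|h|^2\qquad\text{smoothly}.
\]
In particular, the zeros of $\Phi_i$ accumulate only on $S$.
\item[(b)] We have $\mu_{\ep_i}\rightharpoonup|h|^2\vol_g+\mu_S$ with $\spt\mu_S=S$, and $\nu_{\ep_i}\rightharpoonup\|V\|$. The set $S$ is the union of $\spt\|V\|$ and at most $C_\lambda\kappa\Lambda$ points.
\item[(c)] Outside a closed subset of zero length, $S$ is a disjoint union of relatively open geodesic arcs, on each of which $V$ has constant multiplicity.
\end{enumerate}
\end{thm}

Our last result shows that the restriction on the dimension is necessary.

\begin{thm}[Failure in higher dimensions]\label{thm:counter}
Let $n\ge5$ and $\lambda\ge0$. There exist $c,C>0$ such that for each $\ep\in(0,\frac12)$ there is a solution on the unit ball of $\RR^n$ with $|\Phi|\le1$, whose Higgs field vanishes along $\{0\}\times\RR^{n-4}$, and which satisfies
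\[
\mu_\ep(B_1)\le C\ep,\qquad\text{but}\qquad r^{3-n}\mu_\ep(B_r)\ge c/\ep\quad\text{for }r=2\ep^2 .
\]
\end{thm}

Let us outline the proof of Theorem~\ref{thm:main}, taking $\ep=1$. In dimension four, the trace of the stress-energy tensor is the density of $\nu_1$. A non-abelian cluster with energy $k$ and Higgs energy $H$ therefore tends to shrink with a force of size $H$. The surrounding abelian field $h$ and the curvature of $M$ must balance this force. The difficulty is that $k$ is unbounded, while $H$ can be arbitrarily small. We bound the two opposing forces \emph{linearly in $H$}, essentially by $k|h|H$ and $\kappa^2k^2H$. To do so, we build test fields from a homotopy that collapses the high-curvature set at all scales at once. A counting argument then finds a cluster separated from all others by a distance $k^{9/10}$, so that $k|h|\ll1$. Its Higgs energy must be exponentially small, which still allows it to consist of tiny instantons. Applying the same balance near the largest of these gives a contradiction.

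\subsection{Context}
Clearing-out is a basic step in relating an elliptic system to minimal submanifolds; see \cite{BBO} for the Ginzburg--Landau equations, and Pigati--Stern \cite{PS} for the self-dual $U(1)$ Yang--Mills--Higgs equations. Both works rely on monotonicity formulas. For \eqref{eq:YMH} on $3$-manifolds, where the scaling is subcritical, Cheng, Fadel and Lara \cite{CFL} proved clearing-out, gap theorems, and concentration at finitely many points, building on \cite{JT}. They single out the lack of codimension-three monotonicity as a major obstacle to higher dimensions. Theorems~\ref{thm:main}--\ref{thm:limit} overcome this obstacle for $n=4$. Theorem~\ref{thm:counter} shows that for $n\ge5$ no such local formula exists.

For $\lambda=0$, Parise, Pigati and Stern \cite{PPS} proved $\Gamma$-convergence to the $(n-3)$-volume, and asked whether critical points concentrate on stationary rectifiable varifolds. Badran \cite{Bad} constructs solutions concentrating on non-degenerate minimal submanifolds, for $\lambda$ zero or small. Theorem~\ref{thm:limit} goes in the converse direction. For $G_2$ and Calabi--Yau monopoles, concentration on calibrated cycles is known \cite{Li,FO}, and Fadel and Oliveira \cite{FO} show that the failure of monotonicity is precisely what can prevent abelianization away from the cycle. Scale-invariant bounds for divergence-free tensors that do not use monotonicity were recently obtained in \cite{DGPR}. They assume a lower bound on the rank, whereas the stress-energy tensor of an instanton vanishes.

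Several of our tools have precedents. The scaling argument is Derrick's (see \cite[Chapter II]{JT}), and balancing obstructions to Yang--Mills bubbling appear for instance in \cite{WY}. We also use Kostant's connection for Killing fields \cite{Kos}, R\aa de's idea of deriving sharp decay from a refined Kato inequality \cite{Rad}, and a merging procedure reminiscent of the vortex ball construction \cite{Jer,San}. We do not treat $\lambda=0$ in Theorem~\ref{thm:main}, and we do not know whether the additional points in Theorem~\ref{thm:limit}(b) can occur.

\subsection{Notation and conventions}
As in \cite{CFL}, the inner product on $\mathfrak{su}(2)$ is $-2\tr(ab)$, and Laplacians are non-negative operators. We write $D=d+d^*$, and $B_r(A)$ for the open $r$-neighborhood of a set $A$. Constants $c,C$, and those implicit in $\lesssim$, depend only on $\lambda$ unless stated otherwise. A set has \emph{content} at most $m$ if it is covered by balls whose radii sum to at most $m$.

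Replacing $g$ by $\ep^{-2}g$ turns $\ep$ into $1$. In dimension four, it divides $r$, $\mu_\ep$ and $\nu_\ep$ by $\ep$ and multiplies $\kappa$ by $\ep$. From Section~\ref{sec:apriori} through \S\ref{subsec:proof}, we therefore take $n=4$, $\ep=1$ and $|\Phi|\le1$, and write $\mu=e\vol_g$ and $\nu=\sigma\vol_g$. There $\kappa$ is small, and all balls on which we do analysis have radius at most a small multiple of $\kappa^{-1}$.

\subsection{Organization}
Section~\ref{sec:apriori} collects standard estimates. Section~\ref{sec:virial} develops the balance of forces described above, which Section~\ref{sec:clearing} uses to prove Theorems~\ref{thm:main} and~\ref{thm:gap}. Theorems~\ref{thm:limit} and~\ref{thm:counter} are proved in Sections~\ref{sec:limit} and~\ref{sec:counter}, respectively.

\section{A priori estimates for critical points}\label{sec:apriori}

In this section we recall the estimates that hold where the curvature is under control, and then decompose the longitudinal part of the curvature into scales.

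\subsection{Preliminaries}
The identities in \cite[Lemma 3.2]{CFL}, valid in any dimension, give
\begin{gather}
\Delta w+\lambda|\Phi|^2w=|\nabla\Phi|^2,\label{eq:w}\\
|\nabla^*\nabla\nabla\Phi|\lesssim(1+|F|)|\nabla\Phi|,\label{eq:BPhi}\\
\nabla^*\nabla F+\mathcal R(F)=-[\Phi,[F,\Phi]]+\nabla\Phi\mathbin\#\nabla\Phi+F\mathbin\#F.\label{eq:BF}
\end{gather}
Here $\mathcal R$ is the Weitzenb\"ock endomorphism of $g$, and $\#$ stands for a contraction of Lie brackets.

\begin{lemm}\label{lem:standard}
There exist small constants $\delta,\delta_1>0$ such that the following hold.
\begin{enumerate}
\item[(a)] If $r\le1$ and $\mu(B_{2r}(x))\le\delta$, then $|F|\le r^{-2}$ on $B_r(x)$.
\item[(b)] If $r\le1$ and $|F|\le r^{-2}$ on $B_r(x)$, then $|\nabla\Phi|^2+r^2|[F,\Phi]|^2\lesssim r^{-4}\nu(B_r(x))$ on $B_{r/2}(x)$.
\item[(c)] If $r\ge4$ and $|F|+w\le\delta_1$ on $B_r(x)$, then $\sigma+|[F,\Phi]|^2\lesssim e^{-cr}\nu(B_r(x))$ at $x$.
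\end{enumerate}
\end{lemm}
\begin{proof}
The function $\Psi=(|F|^2+|\nabla\Phi|^2)^{1/2}$ satisfies $\Delta\Psi^2\lesssim(1+\Psi)\Psi^2$, so (a) is the classical small-energy estimate. For (b), apply interior gradient estimates to \eqref{eq:BPhi} in local Coulomb gauges \cite{Uhl}, and use $[F,\Phi]=d_\nabla\nabla\Phi$. In the setting of (c), we have $\Delta|\nabla\Phi|^2\le-c|\nabla\Phi|^2$ by \cite[Lemma 3.3(b)]{CFL}, and $\Delta w+cw\le|\nabla\Phi|^2$. Also, (b) and \eqref{eq:w} give $\sigma\lesssim\min\{1,\nu(B_r(x))\}$ on $B_{r-1}(x)$. Comparison with $\cosh(c\dist(\cdot,x))$ yields the decay of $|\nabla\Phi|$ and then of $w$. That of $[F,\Phi]$ follows from (b).
\end{proof}

We call a point \textbf{regular} if $|F|+w\le\delta_1$ there.

\subsection{The longitudinal part}
Let $\hP$ be $\Phi$ times a fixed smooth positive function of $|\Phi|^2$, chosen so that $|\hP|\le1$, and $\hP=\Phi/|\Phi|$ where $|\Phi|\ge\frac12$. Set
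\[
f=\bangle{F,\hP},\qquad j=|df|+|d^*f| .
\]
Since $d_\nabla F=0$ and $\bangle{d^*_\nabla F,\hP}=0$, both $df$ and $d^*f$ are contractions of $\bangle{F,\nabla\hP}$. Hence
\begin{equation}\label{eq:j}
j\lesssim|F||\nabla\Phi|\ \text{ everywhere},\qquad j\lesssim|[F,\Phi]||\nabla\Phi|\ \text{ where }|\Phi|\ge\tfrac12 .
\end{equation}
Where $|\Phi|\ge\frac12$ we also have $|F-f\hP|\le2|[F,\Phi]|$. For a compactly supported Lipschitz $1$-form $\psi$, put
\[
\cJ(\psi)=\Big|\int\psi\wedge df\Big|+\Big|\int\psi\wedge d{*f}\Big| .
\]

Fix an even Schwartz function $\varphi$ with $\varphi(0)=1$ whose Fourier transform is supported in $[-\frac12,\frac12]$, and let $\Pi_r=\varphi(r\sqrt\Delta)$ act on forms. It commutes with $d$ and $d^*$. Moreover, $\Pi_r-\Pi_{2r}=r^2Q_r\Delta$, where $Q_r$ is defined in the same way from $(\varphi(\xi)-\varphi(2\xi))/\xi^2$. By finite propagation speed and elliptic estimates \cite{CGT}, the kernels of $\Pi_r$ and $Q_r$ vanish at distances greater than $r$, and their derivatives of order $i\le4$ are $O(r^{-4-i})$. In particular, these operators apply to locally defined forms. Writing $f_r=\Pi_rf-\Pi_{2r}f$, we obtain
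\begin{gather}
f=\Pi_Lf+\sum_{r=L/2,\,L/4,\dots}f_r,\qquad \big(|\Pi_Lf|+L|\nabla\Pi_Lf|\big)(x)\lesssim L^{-2}\mu(B_L(x))^{1/2},\label{eq:LP1}\\
\big(|f_r|+r|D\Pi_rf|\big)(x)\lesssim\sup\big\{\cJ(\psi):\spt\psi\subset\overline B_r(x),\ |\nabla\psi|\le r^{-4}\big\},\label{eq:LP2}\\
|f_r|(x)\lesssim r^{-3}\int_{B_r(x)}j\lesssim r^{-3}\mu(B_r(x))^{1/2}\nu(B_r(x))^{1/2}.\label{eq:LP3}
\end{gather}

\section{A virial inequality}\label{sec:virial}

The bound \eqref{eq:LP3} involves the square root of the Higgs energy, and we need bounds that are linear in it. In \S\ref{subsec:collapse} we construct the test fields that make this possible. In \S\ref{subsec:weighted} we apply them to solutions, and in \S\ref{subsec:stress} we bring in the stress-energy tensor.

\subsection{Collapsing thin sets}\label{subsec:collapse}
\begin{lemm}\label{lem:collapse}
Let $B=B_r(x_0)$, and let $s$ be a continuous function on $B$ with a positive lower bound. Suppose that $\{s<t\}$ has content at most $mt$ for every $t>0$. Put $t_*=2r/m$.
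\begin{enumerate}
\item[(a)] For each $t_1\in(0,t_*]$ there is a Lipschitz vector field $X$ on $B$ with $|X|\lesssim r$, $|\nabla X|\lesssim1$ and
\[
|\sym\nabla X-g|\lesssim\kappa^2m^2s^2\quad\text{on }\{s<t_1/2\}.
\]
If $t_1=t_*$, the last bound holds on all of $B$.
\item[(b)] For $t_1=cr/m$, there is $\zeta:B\to[0,1]$ with compact support and $|d\zeta|\lesssim1/r$, which equals $1$ on $B_{r/4}(x_0)$ and is locally constant on $\{s<t_1/2\}$.
\item[(c)] If $\alpha$ is a closed $3$-form on $B$ and $\psi$ is a Lipschitz $1$-form supported in $\overline B_{r/4}(x_0)$, then $\big|\int\psi\wedge\alpha\big|\lesssim m\|\nabla\psi\|_\infty\int_Bs|\alpha|$.
\end{enumerate}
\end{lemm}
\begin{proof}
We work in normal coordinates centered at $x_0$. For $t\in2^{\mathbb Z}$, the projection $I^i_t$ of $\{s<t\}$ to the $i$-th axis is open and has length $\lesssim mt$. Define $\gamma_t:B\to B$ by
\[
\gamma_t^i(x)=\int_0^{x^i}1_{\RR\setminus I^i_t}\quad\text{if }t<r/m,\qquad\gamma_t\equiv x_0\quad\text{if }t\ge r/m,
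\]
and interpolate linearly between dyadic values of $t$. Then
\[
|\gamma_t(x)-x|\lesssim mt,\qquad|\partial_t\gamma|\lesssim m,\qquad|d\gamma_t|\lesssim1 .
\]
The map $\gamma_t$ is the identity for small $t$, is constant for $t\ge t_*$, and is locally constant on $\{s<t/2\}$.

(a) On $TM\oplus\mathfrak{so}(TM)\oplus\RR$, consider the connection
\[
\mathbb D_Y(v,A,a)=\big(\nabla_Yv-AY-aY,\ \nabla_YA-R_g(Y,v),\ Ya\big),
\]
whose parallel sections correspond to homothetic vector fields. The first component of its curvature vanishes by the first Bianchi identity, and the third is zero. The second is $O(\kappa^3|v|+\kappa^2|A|+\kappa^2|a|)$. Let $\Sigma(t,x)$ be parallel along $t\mapsto\gamma_t(x)$, with $\Sigma(t_1,x)=(0,0,1)$, and write $\Sigma(0,\cdot)=(X,A,1)$. These paths have length $\lesssim r$, so along them $|v|\lesssim r$ and $|A|\lesssim1$.

Let $(\xi_1,\xi_2,0)$ be the $\mathbb D$-derivative of $\Sigma$ with respect to $x$. Commuting derivatives gives
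\[
\nabla_t\xi_1=\xi_2\,\partial_t\gamma,\qquad|\nabla_t\xi_2|\lesssim\kappa^2m\,(|\xi_1|+|d\gamma_t|),
\]
with $(\xi_1,\xi_2)=(-d\gamma_{t_1},0)$ at $t=t_1$. At $t=0$ we have $\xi_1=\nabla X-A-\mathrm{Id}$, so $|\nabla X|\lesssim1$ by Gronwall's inequality. Now suppose that $s(x)<t_1/2$ or $t_1=t_*$. Then $d\gamma_t(x)=0$ for $t=t_1$ and for all $t>2s(x)$. Thus $\xi_1$ and $\xi_2$ vanish for $t\ge\min\{2s(x),t_1\}$. Integrating twice gives $|\xi_1(0,x)|\lesssim\kappa^2m^2s(x)^2$. Since $A$ is skew, this proves (a).

(b) Take $\zeta=\chi\circ\gamma_{t_1}$, where $\chi$ is a cutoff between $B_{r/2}(x_0)$ and $B_{3r/4}(x_0)$.

(c) We may assume $\psi$ is smooth. Let $u=-\int_0^{t_*}\psi(\partial_t\gamma)\,dt$, so that $|u|\lesssim r^2\|\nabla\psi\|_\infty$. By the homotopy formula,
\[
|\psi-du|=\Big|\int_0^{t_*}\gamma_t^*(\partial_t\gamma\lrcorner\,d\psi)\,dt\Big|\lesssim ms\|\nabla\psi\|_\infty .
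\]
With $\zeta$ as in (b), we have $\psi-d(\zeta u)=\zeta(\psi-du)-u\,d\zeta$. Since $r\lesssim ms$ wherever $d\zeta\neq0$, this form is also $O(ms\|\nabla\psi\|_\infty)$. Finally, $\int d(\zeta u)\wedge\alpha=0$.
\end{proof}

\subsection{Weighted estimates}\label{subsec:weighted}
The function $s$ in the next proposition is a regularity scale which also detects large amounts of energy located further away.

\begin{prop}\label{prop:weighted}
Let $(\nabla,\Phi)$ be a solution on a bounded open set $\Omega$, and let $0<t\le\min\{1,L\}$ and $L\le kt$. Assume that
\[
\mu(\Omega)\le k,\qquad0<H:=\nu(\Omega)\le kt^2,
\]
and that $w$ has average at most $\frac1{10}$ on every ball of radius $L$ in $\Omega$. Put $s_0=(H/k)^{1/2}$ and $\Omega'=\{x:B_{6L}(x)\subset\Omega\}$. Then there is a $1$-Lipschitz function $s:M\to[s_0,t]$ with the following properties.
\begin{enumerate}
\item[(a)] For $\rho\le t$, the set $\{s<\rho\}$ has content $\lesssim k\rho$. If $\mu(B_r(y)\cap\Omega)\ge\delta$, then $s\le\max\{s_0,\dist(\cdot,y)+r\}$.
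\item[(b)] $s=s_0$ on $\Omega'\cap\{|\Phi|<\frac12\}$.
\item[(c)] $\|D\Pi_Lf\|_{L^2(\Omega')}\lesssim kL^{-3}H$, and $\cJ(\psi)\lesssim kH\,\big(\|\nabla\psi\|_\infty+L^{-1}\|\psi\|_\infty\big)$ for $\psi$ supported in $\Omega'$.
\item[(d)] $\displaystyle\int_{\Omega'}s^2\,|F-(\Pi_Lf)\hP|^2\lesssim H$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\omega$ be the restriction of $\mu+s_0^{-2}\nu$ to $\Omega$, which has mass at most $2k$. Define
\[
\widetilde s(x)=\inf\Big\{\frac{\delta\,(\dist(x,y)+r)}{\omega(B_r(y))}:\ \omega(B_r(y))\ge\delta\Big\},\qquad s=\min\{t,\max\{s_0,\widetilde s\,\}\}.
\]
Then $s$ is $1$-Lipschitz. For $\rho\le t$, each point of $\{s<\rho\}$ is the center of a ball $B_r$ with $\omega(B_r)>\delta r/\rho$. Hence (a) follows from Vitali's lemma and the definition.

Let $G=\{\widetilde s>s_0\}$. Off $G$ we have $s=s_0$, while
\begin{equation}\label{eq:growth}
\omega(B_r(x))\le\delta r/s(x)\qquad\text{for }x\in G,\ r\ge s(x).
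\end{equation}
For such $x$ and $r$, we have a local form of (a):
\begin{equation}\label{eq:localcontent}
\{s<\rho\}\cap B_r(x)\ \text{ has content }\lesssim\rho r/s(x)\quad\text{for all }\rho>0 .
\end{equation}
This is trivial if $\rho\ge s(x)/2$. Otherwise, \eqref{eq:growth} forces the balls used above that are centered in $B_r(x)$ to have radius less than $r$. They therefore lie in $B_{2r}(x)$, and we conclude by Vitali's lemma and \eqref{eq:growth}.

Next, let $x\in G$ with $B_L(x)\subset\Omega$, and put $q(x)=s(x)^{-4}\nu(B_{s(x)/2}(x))\le\delta s(x)^{-2}$. By \eqref{eq:growth} and Lemma~\ref{lem:standard}, on $B_{s(x)/4}(x)$ we have
\begin{equation}\label{eq:pointwise}
|F|\lesssim s(x)^{-2},\qquad|\nabla\Phi|^2+s(x)^2|[F,\Phi]|^2\lesssim q(x).
\end{equation}
For $s(x)\le r\le L$, Poincar\'e's inequality shows that the averages of $w$ on $B_{r/2}(x)$ and $B_r(x)$ differ by $\lesssim r^{-1}\nu(B_r(x))^{1/2}\le(\delta s_0/r)^{1/2}$. Summing over dyadic $r$ and using \eqref{eq:pointwise}, we get $w(x)\le\frac1{10}+C\delta^{1/2}$. Hence $|\Phi(x)|\ge\frac12$, provided $\delta$ was fixed small enough. This proves (b).

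Consider the measure $J=sj\vol_g$. By \eqref{eq:j} and \eqref{eq:pointwise}, we have $sj\lesssim q$ at the points just considered, whereas $sj\lesssim s_0^2e+\sigma$ off $G$. Since $s$ is $1$-Lipschitz, Fubini's theorem gives $\int_Yq\lesssim\nu\big(\bigcup_{x\in Y}B_{s(x)/2}(x)\big)$ for any Borel set $Y$ of such points. Consequently,
\begin{equation}\label{eq:Jtotal}
J(B_{4L}(\Omega'))\lesssim H,
\end{equation}
and, for $x\in G\cap\Omega'$ and $s(x)\le r\le2L$,
\begin{equation}\label{eq:Jlocal}
J(B_r(x))\lesssim s_0^2\,\omega(B_{2r}(x))\lesssim s_0r .
\end{equation}

If $x\in\Omega'$ and $\psi$ is supported in $\overline B_L(x)$, then Lemma~\ref{lem:collapse}(c), with $m=Ck$, gives $\cJ(\psi)\lesssim k\|\nabla\psi\|_\infty J(B_{4L}(x))$. A partition of unity at scale $L$ and \eqref{eq:Jtotal} yield the second bound in (c). By \eqref{eq:LP2} we also get $|D\Pi_Lf|(x)\lesssim kL^{-5}J(B_{4L}(x))$, which yields the first.

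It remains to prove (d). The set $\Omega'\setminus G$ contributes $\lesssim s_0^2k=H$, by \eqref{eq:LP1}. On $G\cap\Omega'$ we have $s^2|F-f\hP|^2\lesssim q$, so it suffices to estimate $s\sum_rf_r$ in $L^2(G\cap\Omega')$. If $r\le s(x)/4$, then \eqref{eq:LP3} and \eqref{eq:pointwise} give $s|f_r|\lesssim(r/s)q^{1/2}$ at $x$. These terms sum to $O(q^{1/2})$. If $r>s(x)/4$, then \eqref{eq:localcontent} lets us use Lemma~\ref{lem:collapse}(c) on $B_{4r}(x)$ with $m=Cr/s(x)$. By \eqref{eq:LP2} and \eqref{eq:Jlocal},
\[
s(x)^2|f_r|^2(x)\lesssim r^{-6}J(B_{4r}(x))^2\lesssim s_0r^{-5}J(B_{4r}(x)).
\]
The right-hand side has integral $\lesssim(s_0/r)H$ over $\Omega'$. The square roots of these bounds sum to $O(H^{1/2})$ over dyadic $r>s_0/4$.
\end{proof}

\subsection{The stress-energy tensor}\label{subsec:stress}
\begin{lemm}[Virial inequality]\label{lem:virial}
Let $h$ be a smooth real $2$-form and let $P=F-h\hP$. Given a compactly supported Lipschitz vector field $X$ and function $\zeta$, put $\Xi=|\sym\nabla X-\zeta g|$. Then
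\begin{equation}\label{eq:virial}
\begin{split}
\int\zeta\,d\nu\lesssim{}&\int\Xi\,\big(\sigma+|P|^2+1_{\{|\Phi|<1/2\}}|h|^2\big)\\
&+\int|X|(|f|+|h|)|Dh|+\cJ(X\lrcorner\,h)+\cJ(X\lrcorner\,{*h}).
\end{split}
\end{equation}
\end{lemm}
\begin{proof}
For a real or bundle-valued $2$-form $a$, let $T[a](Y,Z)=|a|^2g(Y,Z)-2\bangle{Y\lrcorner\,a,Z\lrcorner\,a}$, and let $T(a,b)=T[a+b]-T[a]-T[b]$. These tensors are traceless in dimension four. For real forms,
\[
(\operatorname{div}T[a])(X)\vol_g=\pm2\,(X\lrcorner\,a)\wedge d{*a}\pm2\,(X\lrcorner\,{*a})\wedge da,
\]
with signs that are irrelevant here. The tensor $T_\Phi=(|\nabla\Phi|^2+\lambda w^2)g-2\bangle{\nabla\Phi\otimes\nabla\Phi}$ has trace $\sigma$ and norm $\lesssim\sigma$. The stress-energy tensor
\[
T=T_\Phi+T[F]=T_\Phi+T[P]+(1-|\hP|^2)T[h]+\big(T(h,f)-T[h]\big)
\]
of a solution is divergence-free, so $\int\bangle{T,\nabla X}=0$. In the first three terms, replace $\sym\nabla X$ by $\zeta g$. In the last, integrate by parts using the formula above and its polarization.
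\end{proof}

\section{Clearing-out and gap theorems}\label{sec:clearing}

We apply the virial inequality twice: in \S\ref{subsec:cluster} to a large isolated cluster, and in \S\ref{subsec:instantons} far below the unit scale. The two results are combined in \S\ref{subsec:proof}. Below, $c_0$ is a small constant and $k_0$ a large one, both depending only on $\lambda$.

\subsection{Isolated clusters}\label{subsec:cluster}
\begin{prop}\label{prop:cluster}
Let $k\ge k_0$, $\kappa k\le c_0$ and $L=k^{9/10}$. Suppose that $A\subset B_k(x_0)$, that $\mu(B_{21L}(A))\le k/4$, and that every point of $B_{21L}(A)\setminus A$ is regular. Then $\nu(B_{20L}(A))\le e^{-cL}$.
\end{prop}
\begin{proof}
Let $\Omega=B_{20L}(A)$ and $H=\nu(\Omega)\le k$, which we may assume positive. Powers of $k$ are absorbed into $e^{-cL}$ below. By Lemma~\ref{lem:standard}(c) and \eqref{eq:j},
\begin{equation}\label{eq:moat}
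\sigma+|[F,\Phi]|+j\le e^{-cL}\quad\text{on }\Omega\setminus B_L(A).
\end{equation}
The averages of $w^2$ on balls of radius $L$ in $\Omega$ are $O(kL^{-4})$, so Proposition~\ref{prop:weighted} applies with $t=1$. Let $h=\Pi_Lf$. By \eqref{eq:LP1}, we have $|h|+L|\nabla h|\lesssim k^{1/2}L^{-2}$ on $\Omega'$, and $\int_{\Omega'}|h|^2\lesssim k$.

Let $X_0$ be given by Lemma~\ref{lem:collapse}(a) on $B_{2k}(x_0)$, with $m=Ck$ and $t_1=t_*$. Let $\zeta$ be a cutoff between $B_{3L}(A)$ and $B_{4L}(A)$, and put $X=\zeta X_0$. Then
\[
|X|\lesssim k,\qquad|\nabla X|\lesssim k/L,\qquad\Xi\lesssim\kappa^2k^2s^2\zeta+(k/L)1_{\spt d\zeta}.
\]
On $\spt d\zeta$ we have $|\Phi|\ge\frac12$, and $\sigma+|P|\le e^{-cL}$ by \eqref{eq:moat}, \eqref{eq:LP1} and \eqref{eq:LP3}. By parts (b) and (d) of Proposition~\ref{prop:weighted}, the first integral on the right of \eqref{eq:virial} is therefore $\lesssim\kappa^2k^2H+e^{-cL}$. By part (c), each of the other three terms is $\lesssim k^{5/2}L^{-3}H=k^{-1/5}H$. Since $\int\zeta\,d\nu\ge H-e^{-cL}$, we arrive at
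\[
H\lesssim(c_0^2+k^{-1/5})H+e^{-cL},
\]
and the result follows.
\end{proof}

\subsection{Small instantons}\label{subsec:instantons}
Smallness of $\nu$ does not by itself bound the curvature, since an instanton of size $\ell$ costs only about $\ell^2$ in Higgs energy. The next proposition excludes such bubbles.

\begin{prop}\label{prop:instantons}
There is a universal exponent $p_0$ with the following property. If $k\ge k_0$, $\kappa k\le c_0$, and
\[
\mu(B_4(x_*))\le k,\qquad\nu(B_4(x_*))\le k^{-p_0},\qquad|\Pi_1f|\le c_0/k\ \text{ on }B_2(x_*),
\]
then $x_*$ is regular.
\end{prop}
\begin{proof}
We use the parameters
\[
\vartheta=k^{-10},\quad\theta=k^{-100},\quad\beta=k^{-p_1},\quad a=\beta^{20},\quad a_1=a/k^2,\quad\tau=k^{-p_0/5},
\]
where $p_1$ is a large universal number and $p_0$ is much larger still. Implicit constants are absorbed by taking $k_0$ large. Let $h=\Pi_1f$ and $P=F-h\hP$. Since $Dh=\Pi_1Df$, we have $|Dh|+|\nabla Dh|\le\tau$ on $B_2(x_*)$ by \eqref{eq:j}. Interior estimates for $D$ then give $|\nabla h|\lesssim1$ on $B_1(x_*)$.

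\medskip\noindent\emph{Step 1: Locating the bubbles.}
For $x\in B_1(x_*)$, let $r(x)$ be the largest $r\le a_1$ such that $|F|\le r^{-2}$ on $B_r(x)$. Estimate $f-h=\sum f_r$ by \eqref{eq:LP3}, using Lemma~\ref{lem:standard}(b) to bound $j$ pointwise when $r\le r(x)/2$. Estimate $w$ by its average plus its oscillation. This gives
\begin{equation}\label{eq:tiny}
w+|\nabla\Phi|+|P|\le\tau\qquad\text{wherever }r(x)=a_1 .
\end{equation}
By the pigeonhole principle, there is a closed ball $B_*$ centered at $x_*$, with radius in $[a,2a]$, such that $\mu(B_{50a_1}(\partial B_*))\le\delta$. Then $r(x)=a_1$ on $B_{40a_1}(\partial B_*)$. If $r(x)=a_1$ on all of $B_*$, we are done by \eqref{eq:tiny}. We assume otherwise and derive a contradiction.

Define the size of the largest bubble by
\[
\ell=\sup\Big\{r\le a_1:\ \fint_{B_r(x)}w\ge\theta\text{ for some }x\in B_*\Big\},
\]
with $\ell=0$ if there is no such $r$. Since $\theta^2\ell^4\lesssim k^{-p_0}$, we have $\ell\le\tau$. We claim that
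\begin{equation}\label{eq:morrey}
\nu(B_r(x))\lesssim\theta r^2\qquad\text{for }x\in B_*,\ \ell/2\le r\le1 .
\end{equation}
For $r\le a_1/2$, test \eqref{eq:w} against a cutoff supported in $B_{2r}(x)$. For larger $r$, use the hypothesis on $\nu$. Repeating the proof of \eqref{eq:tiny} with \eqref{eq:morrey}, we find that at $x\in B_*$ with $r(x)\ge\ell$,
\begin{equation}\label{eq:apriori}
w+r(x)|\nabla\Phi|+r(x)^2|P|\lesssim(k\theta)^{1/2}.
\end{equation}

Suppose $x\in B_*$ and $\ell\le r(x)<a_1$. There is $y\in\overline B_{r(x)}(x)$ with $|F(y)|=r(x)^{-2}$, and $y\in B_*$ by \eqref{eq:tiny}. By \eqref{eq:apriori}, either $r(y)<\ell$ or $r(y)\le r(x)/2$. As $r(\cdot)$ is bounded below, iterating leads to a point of $Z:=\{y\in B_*:r(y)<\ell\}$ within distance $2r(x)$ of $x$. In particular, $Z\neq\emptyset$ and $\ell>0$.

Each $y\in Z$ has $\mu(B_{2\ell}(y))>\delta$. Thus a maximal $4\ell$-separated subset $\{x_1,\dots,x_N\}$ of $Z$ has $N\le k/\delta$. Put $\rho_i=\dist(\cdot,x_i)$ and $\rho=\min_i\rho_i$. At points of $B_*$ with $\rho\ge8\ell$, either $r(x)=a_1$ or $r(x)\ge\rho/4$. Hence
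\begin{equation}\label{eq:apriori2}
w+\rho|\nabla\Phi|+\rho^2|P|\le k^{-30}\qquad\text{on }B_*\cap\{\rho\ge8\ell\}.
\end{equation}

\medskip\noindent\emph{Step 2: Sharp decay.}
We claim that
\begin{equation}\label{eq:decay}
|P|\lesssim\ell^2\rho^{-4}+\beta,\qquad|\nabla\Phi|\lesssim\ell^{3/2}\rho^{-5/2}+\beta\qquad\text{on }B_{40a_1}(B_*)\cap\{\rho\ge8\ell\}.
\end{equation}
By \eqref{eq:tiny}, it suffices to work in $B_*$, where $\rho_i\le4\beta^{20}$ for all $i$.

Let $(Y,p)$ be one of $(P^+,\frac12)$, $(P^-,\frac12)$ and $(\nabla\Phi,\frac45)$, where $P^\pm$ are the self-dual and anti-self-dual parts. Put $I=|d_\nabla Y|+|d^*_\nabla Y|$. The refined Kato inequalities \cite{CGH,Rad} are algebraic, so they give $|d|Y||\le\varkappa^{1/2}|\nabla Y|+CI$, with $\varkappa=\frac23$ for $P^\pm$ and $\varkappa=\frac34$ for $\nabla\Phi$. Since $1-p\le\varkappa^{-1}-1$ in each case, where $Y\ne0$ we have
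\begin{equation}\label{eq:kato}
\Delta|Y|^p\lesssim|Y|^{p-1}\Big(|\nabla^*\nabla Y|+I\,\frac{|d|Y||}{|Y|}\Big).
\end{equation}
In the region of \eqref{eq:apriori2} we have $|\nabla^*\nabla\hP|\lesssim|\nabla\Phi|^2$, because $\nabla^*\nabla\Phi$ is parallel to $\Phi$. Also, $[F,\Phi]=[P,\Phi]$ and $|F\mathbin\#F|\lesssim|P|^2+|P|$. Therefore \eqref{eq:YMH}, \eqref{eq:BPhi} and \eqref{eq:BF} give
\begin{equation}\label{eq:sources}
\begin{aligned}
Y=P^\pm:&\quad I\lesssim|\nabla\Phi|+\tau,&&|\nabla^*\nabla Y|\lesssim|P|+|P|^2+|\nabla\Phi|+|\nabla\Phi|^2+\tau;\\
Y=\nabla\Phi:&\quad I\lesssim1+|P|,&&|\nabla^*\nabla Y|\lesssim(1+|P|)|\nabla\Phi| .
\end{aligned}
\end{equation}

For $l\ge8\ell$, define on $B_*\cap\{\rho\ge l\}$ the functions $y=l/\rho\le1$ and
\[
U_1=\vartheta\,l^{-p'}\sum_i\Big(2\big(l/\rho_i\big)^2-\big(l/\rho_i\big)^{5/2}\Big),\qquad U_2=\frac\beta N\sum_i\big(1-\rho_i^{1/4}\big),
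\]
where $p'=1$ for $Y=P^\pm$ and $p'=\frac45$ for $Y=\nabla\Phi$. Our barrier is $b=(U_1+U_2)^{1/p}$, denoted $b_P$ and $b_\Phi$ in the two cases. We have $|db|\lesssim b/\rho$ and
\begin{gather}
\frac{\vartheta^2y^2}{\rho^2}+c\beta^2\le b_P\lesssim\frac{k^2\vartheta^2y^2}{\rho^2}+\beta^2,\notag\\
\frac{\vartheta^{5/4}y^{3/2}}\rho+c\beta^{5/4}\le b_\Phi\lesssim\frac{(k\vartheta)^{5/4}y^{3/2}}\rho+\beta^{5/4},\label{eq:bsize}\\
\rho^2\Delta b^p\ge ck^{-1}\big(y^{1/2}U_1+\rho^{1/4}U_2\big)-C\rho^2U_1 .\label{eq:slack}
\end{gather}
We show that $|Y|<b$ for all three choices of $Y$ and all $l\ge8\ell$. Taking $l=8\ell$ then gives \eqref{eq:decay}.

If this fails, take the largest $l$ for which it does; for large $l$ the domain is empty. For this $l$ we have $|Y|\le b$ in all three cases, with equality for some $Y$ at some point $x$. By \eqref{eq:apriori2} and \eqref{eq:tiny}, $x$ lies neither on $\{\rho=l\}$ nor on $\partial B_*$. Hence $d|Y|=db$ and $\Delta|Y|^p\ge\Delta b^p$ at $x$. By \eqref{eq:kato} and \eqref{eq:sources}, and since $\rho b_\Phi\le1$, at $x$ we have
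\begin{equation}\label{eq:touch}
\frac{\rho^2\Delta b^p}{b^p}\lesssim\rho^2(1+b_P)+\frac{\rho b_\Phi}{b_P}+\frac{\rho(1+b_P)}{b_\Phi}\lesssim k^{-5}y^{1/2}+\rho\beta^{-2}\lesssim k^{-5}y^{1/2}+\rho^{9/10}.
\end{equation}
The middle step uses \eqref{eq:bsize} and its consequence $b_P\gtrsim(\vartheta y/\rho)^{3/2}\beta^{1/2}$. Now we distinguish two cases.
\begin{enumerate}
\item[(i)] If $U_1\ge U_2$ at $x$, then $y\gtrsim\beta\rho\gtrsim\rho^{21/20}$. By \eqref{eq:slack}, the left-hand side of \eqref{eq:touch} is $\gtrsim k^{-1}y^{1/2}$, while the right-hand side is $\lesssim k^{-5}y^{1/2}$.
\item[(ii)] If $U_1\le U_2$ at $x$, then $y\le\rho^{2/3}$. The left-hand side is $\gtrsim k^{-1}\rho^{1/4}$, while the right-hand side is $\lesssim\rho^{1/3}$.
\end{enumerate}
Both are impossible, since $k$ is large and $\rho\le4\beta^{20}$. This proves \eqref{eq:decay}.

\medskip\noindent\emph{Step 3: Choice of a radius.}
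Pick $x_0\in B_*$ with $\fint_{B_\ell(x_0)}w\ge\theta$. For $x\in B_{a_1}(x_0)$ and $\ell\le r\le a_1$, the bounds \eqref{eq:morrey} and \eqref{eq:decay} give $\int_{B_r(x)}|\nabla\Phi|^2\lesssim k\ell^2+\beta^2r^4$. Applying Poincar\'e's inequality on dyadic balls, starting from radius $a_1$, we deduce
\begin{equation}\label{eq:wavg}
\fint_{B_r(x)}w\lesssim\frac{k^{1/2}\ell}r+\beta,\qquad\int_{B_r(x)}w^2\lesssim k\ell^2r^2+\beta^2r^4 .
\end{equation}
For $r_1=Ck^{1/2}\ell/\theta$, the average of $w$ on $B_{r_1}(x_0)$ is at most $\theta/2$. So $\theta^2\ell^4\lesssim r_1^2\,\nu(B_{r_1}(x_0))$, again by Poincar\'e's inequality. It follows that
\[
k^{-402}\ell^2\le\nu(B_r(x_0))\lesssim k\ell^2\qquad\text{whenever}\quad\beta^{-1}\ell^2\le r^4\le\beta^{-3/2}\ell^2 .
\]
The endpoints of this range of radii have ratio $k^{p_1/8}$. As $p_1$ is large, we can therefore find $L$, with $L/10$ and $10L$ both in the range, such that
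\begin{equation}\label{eq:doubling}
k^{-402}\ell^2\le H:=\nu(B_{10L}(x_0))\le2\,\nu(B_{L/10}(x_0)).
\end{equation}
Note that $L\le\beta^{-3/8}\tau^{1/2}$ is smaller than any prescribed power of $\beta$, once $p_0$ is large.

\medskip\noindent\emph{Step 4: The virial inequality.}
By \eqref{eq:wavg} and $H\lesssim k\ell^2\le k\beta L^4$, Proposition~\ref{prop:weighted} applies on $\Omega=B_{10L}(x_0)$ with $t=L/k$. Use Lemma~\ref{lem:collapse} on $B=B_L(x_0)$, with $m=Ck$ and $t_1=cL/m$, to get a vector field $X_0$ and a cutoff $\zeta$. For $X=\zeta X_0$ we have $|X|\lesssim L$, $|\nabla X|\lesssim1$, and $\Xi\lesssim\kappa^2k^2s^2$ on $\{s<t_1/2\}$. By Proposition~\ref{prop:weighted}(a), and since $s_0\lesssim\ell\ll t_1$, the rest of $B$ lies in $B'=B\cap\{\rho\ge cL/k\}$. There, \eqref{eq:decay} and \eqref{eq:wavg} give
\[
\int_{B'}\sigma+|P|^2\lesssim\frac{k^8\ell^4}{L^4}+\frac{k^5\ell^3}L+k\ell^2L^2+\beta^2L^4\lesssim k^8\beta^{1/2}\ell^2 .
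\]
Next, \eqref{eq:decay}, together with H\"older's inequality on $\{\rho<8\ell\}$, yields
\[
\int_{B_{2L}(x_0)}|F|\lesssim k\ell^2\log(L/\ell)+L^4\lesssim L^4\log(1/L).
\]
Thus $|\Pi_Lf|\lesssim\log(1/L)$ on $B$, and Proposition~\ref{prop:weighted}(d) gives $\int_Bs^2|P|^2\lesssim H+L^{9/2}$. The same $L^1$ bound shows that the term of \eqref{eq:virial} containing $Dh$ is $\lesssim L^{9/2}$. So is the volume of $B\cap\{|\Phi|<\frac12\}\subset\{\rho<8\ell\}$. Finally, by Proposition~\ref{prop:weighted}(c),
\[
\cJ(X\lrcorner\,h)+\cJ(X\lrcorner\,{*h})\lesssim k\,(c_0/k+L)H .
\]
Since $L^{9/2}\le\beta\ell^2$, Lemma~\ref{lem:virial} and \eqref{eq:doubling} give
\[
H\lesssim(c_0^2+c_0+kL)H+k^8\beta^{1/2}\ell^2 .
\]
For $c_0$ small, this contradicts the lower bound in \eqref{eq:doubling}.
\end{proof}

\subsection{Proof of clearing-out}\label{subsec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
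After rescaling, $\ep=1$ and the ball is $B_R$ with $R\ge1/\eta$. Let $\alpha=\frac{19}{20}$. We choose $K\ge k_0$ large depending on $\Lambda$, then $\theta_*$ small depending on $K$, and finally $\eta\le\theta_*$ small. The restriction $\omega$ of $\mu+\theta_*^{-1}\nu$ to $B_R$ has mass at most $\mu(B_R)+R\le(\Lambda+1)R$. Let $Z$ be the set of points of $B_{3R/4}$ that are not regular.

\medskip\noindent\emph{Step 1: Covering $Z$.}
Suppose that $x\in B_{3R/4}$ satisfies $\omega(B_r(x))\le r^{1/\alpha}$ for all $r\ge K^\alpha$. Then $\mu(B_4(x))\le K$ and $\nu(B_4(x))\le\theta_*K$. Summing \eqref{eq:LP3} over dyadic $r$ between $1$ and about $R/10$, and using \eqref{eq:LP1}, we get
\[
|\Pi_1f|\lesssim\theta_*^{1/2}K+\Lambda^{1/2}R^{-3/2}\quad\text{on }B_2(x).
\]
Since $\kappa K\le\kappa R\le c_0$, Proposition~\ref{prop:instantons} with $k=K$ shows that $x$ is regular.

Hence for each $x\in Z$ there is a largest radius $r_x\ge K^\alpha$ with $\omega(B_{r_x}(x))\ge r_x^{1/\alpha}$. By Vitali's lemma, $Z$ is covered by finitely many balls $B_{5r_x}(x)$, with $x\in Z$, whose \emph{weights} $r_x^{1/\alpha}\ge K$ sum to at most $\omega(B_R)$.

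\medskip\noindent\emph{Step 2: Finding an isolated cluster.}
Start with each of these balls as a cluster. Whenever two clusters of weights $m\le m'$ are at distance less than $m^\alpha$, replace them by their union, with weight $m+m'$. Continue until this is no longer possible. Since
\[
m^\alpha+m'^\alpha-(m+m')^\alpha\ge(1-\alpha)m^\alpha,
\]
induction shows that a cluster of weight $m$ has diameter at most $30K^{\alpha-1}m-20m^\alpha$.

Suppose that $Z$ meets $B_{2R/3}$, and start from a cluster containing such a point. If the current cluster has weight $m$ and another one lies at distance less than $m^\alpha$, then the latter has strictly smaller weight, and we move to it. We end at a cluster $A$, of weight $m$, whose distance to all the others is at least $m^\alpha$. The diameters and the numbers $m^\alpha$ of the clusters visited sum to at most $30K^{\alpha-1}(\Lambda+1)R\le R/100$. Therefore $B_{m^\alpha}(A)\subset B_{3R/4}$, and every point of $B_{m^\alpha}(A)\setminus A$ is regular.

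\medskip\noindent\emph{Step 3: Conclusion.}
Let $x\in Z$ be the center of one of the balls forming $A$. Then $B_{m^\alpha}(A)\subset B_m(x)$ and $m>r_x$, so that $\omega(B_m(x))\le m^{1/\alpha}$. Put
\[
k=m+4\mu(B_{m^\alpha}(A))\le5m^{1/\alpha},\qquad L=k^{9/10}.
\]
We have $21L\le m^\alpha$, because $\frac9{10}<\alpha^2$ and $m\ge K$. Also, $\kappa k\le5\kappa(\mu(B_R)+R)\le c_0$. Proposition~\ref{prop:cluster} gives $\nu(B_{20L}(x))\le e^{-cL}\le k^{-p_0}$. By \eqref{eq:LP1} and \eqref{eq:LP3}, it follows that
\[
|\Pi_1f|\lesssim k^{1/2}L^{-2}=k^{-13/10}\quad\text{on }B_2(x).
\]
Proposition~\ref{prop:instantons} now shows that $x$ is regular, contradicting $x\in Z$.

Thus all points of $B_{2R/3}$ are regular. By Lemma~\ref{lem:standard}(c) and \eqref{eq:j}, we have $\sigma+|[F,\Phi]|^2+j^2\lesssim e^{-cR}\nu(B_R)$ on $B_{3R/5}$, which gives \eqref{eq:main2}. Using \eqref{eq:LP1} at scale $R/10$, together with \eqref{eq:LP3}, we get $|f|^2\lesssim R^{-4}\mu(B_R)$ on $B_{R/2}$. This gives \eqref{eq:main1}.
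\end{proof}

\subsection{Proofs of the gap theorems}
We now return to general $\ep$. For a solution on all of $M$, the function $v=|\Phi|^2-1$ satisfies $\Delta v\le-\lambda\ep^{-2}v^2$ where it is positive. Hence $|\Phi|\le1$, by the maximum principle of Cheng and Yau \cite{CY}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
(a) Fix $r>0$ with $\kappa r\le c/2$. If $\theta_{\rm gap}$ is small, Theorem~\ref{thm:main} applies with $\Lambda=1$ on every ball of radius $r$. By \eqref{eq:main2}, the supremum over $M$ of the density of $\nu_\ep$ is finite, and is at most $Ce^{-cr/\ep}$ times itself. For small $\ep$, it therefore vanishes.

(b) Let $\theta_\lambda=\min\{1,\eta(\lambda,1)/4\}$. If the conclusion fails, Theorem~\ref{thm:main} applies on a sequence of balls $B_R$ with $R\to\infty$, and \eqref{eq:main1} gives $e_\ep\equiv0$.
\end{proof}

\section{Asymptotic analysis of critical points}\label{sec:limit}

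In this section we prove Theorem~\ref{thm:limit}. Passing to a subsequence, we may assume that $\mu_{\ep_i}\rightharpoonup\mu_\infty$ and $\nu_{\ep_i}\rightharpoonup\nu_\infty$, and that $h_i=\ep_i^{1/2}\bangle{F_{\nabla_i},\Phi_i}\rightharpoonup h$ weakly in $L^2$. We may also assume that the stress-energy tensors, divided by $\ep_i$, converge to a tensor-valued measure $T_\infty$. This limit is symmetric and divergence-free, with trace $\nu_\infty$. Since $\|Dh_i\|_{L^1}\lesssim\ep_i^{1/2}\Lambda$, the form $h$ is harmonic.

\subsection{The blow-up set}
With $c$ as in Theorem~\ref{thm:main}, define
\[
S=\spt\nu_\infty\cup\{x:\kappa\,\mu_\infty(\{x\})\ge c/2\}.
\]
The second set has at most $2\kappa\Lambda/c$ points. If $x\notin S$, then Theorem~\ref{thm:main} applies for large $i$ on a small fixed ball $B_r(x)$, with $1+\Lambda/r$ in the role of $\Lambda$. This gives the exponential decay in part (a). It extends to all derivatives of $\nabla_i\Phi_i$, $w_i$ and $[F_{\nabla_i},\Phi_i]$, by elliptic estimates at scale $\ep_i$. Hence $Dh_i\to0$ smoothly near $x$. It follows that $h_i\to h$ and $\ep_i^{-1}e_{\ep_i}\to|h|^2$ smoothly, and that $T_\infty=T[h]\vol_g$ on $M\setminus S$. This proves (a).

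If $x\in\spt\nu_\infty$, then $\mu_\infty(\overline B_r(x))\ge\theta_\lambda r$ for all small $r$, since otherwise Theorem~\ref{thm:main} would give $\nu_\infty=0$ near $x$. A covering argument yields $\cH^1(S)\lesssim\Lambda$. In particular, $S$ has zero volume, so $\mu_S=\mu_\infty-|h|^2\vol_g$ is the restriction of $\mu_\infty$ to $S$. As $\nu_\infty\le4\mu_S$, its support is all of $S$.

\subsection{The limiting network}
The measure $T_S=T_\infty-T[h]\vol_g$ is symmetric, divergence-free and carried by $S$, and its trace is $\nu_\infty$. We use the following case of \cite[Theorem 1.3]{ADHR}: if the divergence of a matrix-valued measure is a measure, then its polar has rank at most one almost everywhere on any set of zero $\cH^2$-measure. Applied in charts, this gives $T_S=(\xi\otimes\xi)\,\nu_\infty$ for a unit vector field $\xi$. The lines $\RR\xi$ therefore define a stationary $1$-varifold $V$ with $\|V\|=\nu_\infty$. Its density is positive $\|V\|$-almost everywhere, because $\cH^1(S)<\infty$. By Allard's theorem \cite{All}, $V$ is rectifiable. This proves (b).

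For (c), let $\Gamma\subset\spt\|V\|$ be a rectifiable set carrying $\|V\|$, and let $x\in\spt\|V\|$. By the monotonicity formula for $V$, the function $r\mapsto\|V\|(B_r(x))$ has positive derivative at almost every small $r$. Thus $\Gamma$ meets almost every small sphere about $x$, and $\cH^1(\Gamma\cap B_r(x))\ge r$. Since $\Gamma$ has density zero at $\cH^1$-almost every point outside it, we get $\cH^1(S\setminus\Gamma)=0$. So $S$ is rectifiable, and $\cH^1$-almost every $x\in S$ satisfies $\cH^1(S\cap B_r(x))<3r$ for small $r$.

Fix such an $x\in\spt\|V\|$. By the coarea inequality, there is a small convex ball $B$ about $x$ such that $S\cap\partial B\subset\{p,q\}$ for two distinct points of $\partial B$, and such that the restriction $V'$ of $V$ to $B$ has bounded first variation. Then
\[
\delta V'(X)=\bangle{v_p,X(p)}+\bangle{v_q,X(q)}
\]
for some vectors $v_p$ and $v_q$. Take for $X$ the gradient of the convex function $(\dist(\cdot,\exp_p(tv_p))^2+t^4)^{1/2}$, and let $t\to0^+$. With $d_p=\dist(\cdot,p)$, Fatou's lemma gives
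\[
0\le\int_B\nabla^2d_p(\xi,\xi)\,d\|V\|\le|v_q|-|v_p| .
\]
The same holds with $p$ and $q$ exchanged, so both integrals vanish. Hence $\xi$ is parallel to both $\nabla d_p$ and $\nabla d_q$ almost everywhere in $B$. This confines $V'$ to the geodesic from $p$ to $q$, and the constancy theorem \cite{All} shows that its multiplicity is constant. This proves (c).\qed

\section{Counterexamples in higher dimensions}\label{sec:counter}

When $n\ge5$, a sheet of small instantons can be held open from the boundary of the domain. We construct such a sheet by reducing \eqref{eq:YMH} to a cooperative system with explicit barriers. By taking products, it suffices to prove Theorem~\ref{thm:counter} for $n=5$. We put $R=1/\ep$, rescale so that the parameter in \eqref{eq:YMH} is $1$, and work on $\{(z,t)\in\RR^4\times\RR:r=|z|<R,\ |t|<R\}$.

\subsection{A symmetric ansatz}
Let $T_1,T_2,T_3$ be an orthonormal basis of $\mathfrak{su}(2)$ with $[T_1,T_2]=T_3$. View $\mathrm g=z/|z|$ as an element of $SU(2)$, and write $\mathrm g^{-1}d\mathrm g=\sum\omega^iT_i$. For functions $a,b,u$ of $(r,t)$, set
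\[
\nabla=d+a\,\omega^3T_3+b\,(\omega^1T_1+\omega^2T_2),\qquad\Phi=uT_3 .
\]
These are the configurations fixed by a compact symmetry group. It is generated by left multiplication by $SU(2)$ and right multiplication by the normalizer of $\exp(\RR T_3)$. The latter is combined with the corresponding constant gauge transformation and, on the non-identity component, with $\Phi\mapsto-\Phi$. The energy density is
\[
\frac{4|da|^2+8|db|^2}{r^2}+\frac{16(a-b^2)^2+32b^2(1-a)^2}{r^4}+|du|^2+\frac{8b^2u^2}{r^2}+\frac\lambda4(1-u^2)^2 .
\]
Let $\cL=(r\partial_r)^2+r^2\partial_t^2$. By symmetric criticality \cite{Pal}, \eqref{eq:YMH} reduces on $\{r>0\}$ to
\begin{equation}\label{eq:reduced}
\begin{aligned}
\cL a&=4(a-b^2)-8b^2(1-a),\\
\cL b&=4b(b^2-a)+4b(1-a)^2+r^2u^2b,\\
\cL u+2r\partial_ru&=8b^2u-\tfrac\lambda2r^2(1-u^2)u .
\end{aligned}
\end{equation}
For $a,b,u\in[0,1]$, this system is cooperative in $(a,b,-u)$. When $a=b=\phi$, the first two right-hand sides equal $4\phi(1-\phi)(1-2\phi)$, plus $r^2u^2\phi$ in the second.

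\subsection{Barriers}
Let $\rho=1/R$, and set
\[
\phi_+=\frac{\rho^2}{\rho^2+r^2},\qquad u_-=1-\phi_+ .
\]
This is the standard instanton of size $\rho$ together with its covariantly harmonic Higgs field (compare \cite{LT}). We have $\cL\phi_+=4\phi_+(1-\phi_+)(1-2\phi_+)$ and $\cL u_-+2r\partial_ru_-=8\phi_+^2u_-$. Thus the triple $(\phi_+,\phi_+,u_-)$ is a supersolution of the first two equations and a subsolution of the third. Its energy is $\lesssim R$.

For the opposite barrier, let $\rho'$ be very small depending on $R$ and $\lambda$, and set
\[
y=\log(r/\rho')+8t-16r^2,\qquad\phi_-=\frac1{1+e^{2y}},\qquad u_+=\min\{1,4e^y\}.
\]
We have $e^y\ge r/\rho$, so $\phi_-\le\phi_+$ and $u_-\le u_+$. Moreover, $r$ is as small as we like on $\{y<0\}$. From $\cL y=-64r^2$ and $(r\partial_ry)^2+r^2(\partial_ty)^2=1+1024r^4$, we compute
\[
\cL\phi_--4\phi_-(1-\phi_-)(1-2\phi_-)=r^2\phi_-(1-\phi_-)\big(128+4096\,(1-2\phi_-)r^2\big).
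\]
The last factor is at least $64$, and $1-\phi_-\ge\frac12\min\{1,e^{2y}\}$. So the right-hand side is at least $r^2u_+^2\phi_-$. Next, on $\{4e^y<1\}$ we have $8\phi_-^2>7$, whereas $\cL u_++2r\partial_ru_+=(3+O(r^2))u_+$. The constant $1$ is also a supersolution of the third equation. Hence $(\phi_-,\phi_-,u_+)$ is a subsolution of the first two equations and a weak supersolution of the third.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Minimize the energy among triples with $\phi_-\le a,b\le\phi_+$ and $u_-\le u\le u_+$. A minimizer exists by the direct method, and its energy is $\lesssim R$. With two of the components frozen, the third minimizes a scalar functional between a subsolution and a supersolution, by cooperativity. It therefore solves its equation, by the argument of \cite[Theorem I.2.4]{Str}, which uses only compactly supported variations. Thus \eqref{eq:reduced} holds on $\{r>0\}$.

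Near the axis, the barriers give $1-a=O(r^2)$, $1-b=O(r^2)$ and $u=O(r)$. Interior estimates on balls of radius $r/2$ then give $|da|+|db|=O(r)$ and $|du|=O(1)$. Apply the gauge transformation $\mathrm g$, which trivializes the flat connection $a=b=1$. The connection form and the Higgs field then extend across the axis as Lipschitz fields that vanish there, and they solve \eqref{eq:YMH} weakly. The connection form is a combination of the co-closed forms $\omega^i\,\mathrm gT_i\mathrm g^{-1}$, with coefficients depending on $(r,t)$, so it is in Coulomb gauge. By elliptic regularity, the solution is smooth.

Scaling back, we get $\mu_\ep(B_1)\lesssim\ep^2R=\ep$. Finally, for each $t$, the function $b$ passes from $1$ to a value at most $\frac12$ as $r$ goes from $0$ to $\rho$. Since $(a-b^2)^2+2b^2(1-a)^2\ge c$ when $b\in[\frac12,\frac34]$, Young's inequality shows that each slice $\{r\le\rho\}\times\{t\}$ carries energy at least $c$. The ball of radius $2\rho$ thus has energy at least $c\rho$. Scaling back gives $r^{3-n}\mu_\ep(B_r)\ge c/\ep$ for $r=2\ep^2$.
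\end{proof}

\end{document}
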